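# Unitary representations of affine Hecke algebras with unequal parameters: canonical scaling and global bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal H(\mathcal R,q)$ be an affine Hecke algebra with positive, possibly unequal, parameters. We realize all its irreducible unitary representations as monodromy of Hermitian flat connections, in such a way that replacing $q$ by $q^\epsilon$ multiplies the connection form by $\epsilon$.

This has two consequences. The maximal $C^*$-algebras of the $\mathcal H(\mathcal R,q^\epsilon)$, $\epsilon\neq0$, are canonically isomorphic. Moreover, when parameters and exponents are rational, an irreducible representation is unitary if and only if it comes from a polarized $W$-graph with the matching central character. This is a model over Laurent polynomials with bounded degrees and an almost orthonormal basis. The proof uses neither geometric realizations nor Lusztig's conjectures on unequal parameters.

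## Introduction

Let $\mathcal R=(X,R_0,Y,R_0^\vee,F_0)$ be a based root datum with extended affine Weyl group $W$, and let $q$ be a positive parameter function. Two theories describe how the tempered representations of $\mathcal H(\mathcal R,q)$ depend on $q$.

The first is analytic. Solleveld [Sol] used the Plancherel theorem to construct isomorphisms between the reduced $C^*$-algebras for $q$ and $q^\epsilon$. They involve choices and are piecewise analytic in $\epsilon$.

The second is algebraic. Lusztig's asymptotic algebra [Lu2] places tempered representations in polynomial families, described by $W$-graphs. For unequal parameters it rests on the conjectures in [Lu4]; the known cases are listed in [DP]. Algebraic dependence on unequal parameters is raised as an expectation in [Sol, Chapter 4].

We develop versions of both theories for the whole unitary dual, where no Plancherel theorem is available. Our starting point is a category $\mathcal D$ of pairs $(E,\Lambda)$, where $E$ is a representation of $W$ and $\Lambda$ is a constant $\mathrm{End}(E)$-valued 1-form on $X\otimes\mathbb C$. To such a pair we attach
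$$\omega=\Lambda+\sum\nolimits_{s}\log q(s)\; s\; d\log \ell_s ,$$
where $s$ runs over all affine reflections and $\ell_s=0$ is the wall of $s$.

**Theorem 1** (see Theorem 2.5). *For $\epsilon\in\mathbb R^\times$, the monodromy of $d-\frac{\epsilon}{2\pi i}\omega$ gives a bijection from the simple objects of $\mathcal D$ to $\mathrm{Irr}\,\mathcal H(\mathcal R,q^\epsilon)$. A Hermitian form on $E$ is invariant for this Hecke algebra if and only if it is $W$-invariant and makes $\Lambda$ self-adjoint.*

It was already known that unitarity survives scaling [Sol] and reduction to graded Hecke algebras [BM], see also [TU]. The advantage of Theorem 1 is that one formula, on one Hilbert space, covers all central characters and all $\epsilon$. That leads to the next result.

**Theorem 2** (see Theorem 3.2). *There are canonical injective $*$-homomorphisms*
$$\zeta_\epsilon:C^*_{\max}(\mathcal R,q^\epsilon)\to C^*_{\max}(\mathcal R,q)\qquad(\epsilon\in\mathbb R),$$
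*which are bijective for $\epsilon\ne0$. The maps $\epsilon\mapsto\zeta_\epsilon(N_w)$ extend to entire functions. For $\epsilon>0$ the $\zeta_\epsilon$ descend to the reduced $C^*$-algebras.*

In particular, the Iwahori part of the full $C^*$-algebra of a split adjoint $p$-adic group does not depend on the local field.

Our main result replaces these transcendental families by polynomial ones. Write $q(s)=v_0^{2L(s)}$ with $v_0>1$. Represent central characters by $u\,v_0^{2\nu}$, with $u$ a unitary character of $X$ and $\nu\in Y\otimes\mathbb R$.

**Theorem 3** (see Theorem 4.1). *Suppose that $L$ is positive and rational, and let $\pi$ be irreducible with $\nu$ rational. Then $\pi$ is unitary if and only if it is the specialization at $v=v_0$ of a module over $\mathbb C[v^r:r\in\mathbb Q]$, with central character $uv^{2\nu}$, that has a basis $b_1,\dots,b_n$ with the following properties.*

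- *There are sets $I_j$ of simple affine reflections such that*
$$N_sb_j=v^{L(s)}b_j\ \ (s\in I_j),\qquad N_sb_j=-v^{-L(s)}b_j+\sum_{i:\,s\in I_i}\mu^s_{ij}b_i\ \ (s\notin I_j),$$
*where $\mu^s_{ij}$ involves only powers $v^r$ with $-L(s)\le r<L(s)$.*
- *Elements of length zero act by constant matrices.*
- *There is an invariant Hermitian form for which $(b_i,b_j)-\delta_{ij}$ involves only negative powers of $v$.*

With equal parameters, $W$-graphs for irreducible representations of finite Weyl groups are due to Gyoja [Gyo]. Almost orthonormal bases of standard modules were conjectured by Lusztig [Lu3] and established by Bezrukavnikov and Mirković [BeMi]. We know of no earlier general result of this kind for non-tempered unitary representations, even with equal parameters. For rational $L$, Theorem 3 covers all tempered representations, all unitary representations with half-integral exponents, and the rational points of all complementary series.

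To prove it, we let $\epsilon$ run through a complex half-plane. The monodromy is eventually periodic there, so it defines a vector bundle on $\mathbb C^\times$, which the inner product extends to $\mathbb P^1$. If this bundle were not projectively trivial, we would obtain a nonzero function forbidden by Carlson's theorem.

Several ingredients are borrowed. When $X$ acts trivially on $E$, our connection is Cherednik's affine Knizhnik–Zamolodchikov connection [Che, Op2], written in Drinfeld's generators [Dri]. The use of an imaginary coupling constant to obtain unitarity follows [Boa]. Lemma 4.3 adapts Opdam's construction of shift operators from monodromy [Op1]. Producing a basis from three lattices is Kashiwara's method of balanced triples [Kas].

The results have limits. They do not list the unitary dual. Our $W$-graphs are more general than those of Kazhdan and Lusztig, because we do not prove that $\mu^s_{ij}$ is invariant under $v\mapsto v^{-1}$, nor exclude the exponent $-L(s)$. We make no claim about Schwartz algebras or about the conjectures in [Lu4].

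## 1. Preliminaries

### 1.1 Affine Hecke algebras

Let $W_0$ be the Weyl group of $\mathcal R$, with longest element $w_0$. We allow a finite group $\Gamma$ of diagram automorphisms, and put $W_0'=W_0\rtimes\Gamma$ and $W=X\rtimes W_0'$.

The group $W$ acts on $\mathfrak v=X\otimes\mathbb R$, and $t_x$ denotes translation by $x$. The reflection $s_{\alpha,n}=t_{n\alpha}s_\alpha$ has the wall $\langle x,\alpha^\vee\rangle=n$. Let $C$ be the fundamental alcove and $S$ the set of reflections in its walls.

Fix a real-valued function $L$ on the reflections $s_{\alpha,n}$, invariant under conjugation by $W$. Then
$$L(s_{\alpha,n})=L_\alpha^++(-1)^nL_\alpha^-,$$
and $L_\alpha^-=0$ unless $\alpha^\vee\in2Y$.

For $c\in\mathbb C$ write $v^r=e^{\pi icr}$. The algebra $\mathcal H_c$ has a basis $\{N_w:w\in W\}$ and relations
$$N_wN_{w'}=N_{ww'}\ \text{ if }\ell(ww')=\ell(w)+\ell(w'),\qquad (N_s-v^{L(s)})(N_s+v^{-L(s)})=0\ \ (s\in S).$$
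For $L=\log q$ and $c=\epsilon/2\pi i$ this is $\mathcal H(\mathcal R,q^\epsilon)\rtimes\Gamma$. For imaginary $c$ it is a $*$-algebra, with $N_w^*=N_{w^{-1}}$.

The Bernstein elements $\theta_x$ $(x\in X)$ are multiplicative in $x$ and equal $N_{t_x}$ for dominant $x$. Their joint eigenvalues in a representation are its *weights*. The algebra $\mathcal H_c$ is finite over its centre $\mathbb C[X]^{W_0'}$. Its irreducible representations have dimension at most $|W_0'|$.

### 1.2 Graded Hecke algebras

For a unitary character $u$ of $X$ put $R_u=\{\alpha\in R_0:s_\alpha u=u\}$. The stabilizer of $u$ in $W_0'$ is $W_u=W(R_u)\rtimes\Gamma_u$, where $\Gamma_u$ preserves $R_u^+$. Set
$$k_{u,\alpha}=L_\alpha^\pm\ \text{ if }u(\alpha)=\pm1,\qquad k_{u,\alpha}=0\ \text{ otherwise}.$$
This vanishes for $\alpha\notin R_u$.

The algebra $\mathbb H_u$ is generated by $W_u$ and commuting elements $\xi(\eta)$, linear in $\eta\in\mathfrak v$, subject to
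$$\xi(\eta)s_\alpha-s_\alpha\xi(s_\alpha\eta)=k_{u,\alpha}\langle\eta,\alpha^\vee\rangle,\qquad \gamma\xi(\eta)\gamma^{-1}=\xi(\gamma\eta)\tag{1.1}$$
for simple roots $\alpha$ of $R_u$ and $\gamma\in\Gamma_u$. We need only a numerical consequence of Lusztig's reduction theorems.

**Theorem 1.1** ([Lu1], [Sol, Corollary 2.1.5]). *Let $\epsilon=2\pi ic\in\mathbb R^\times$ and $\nu\in Y\otimes\mathbb R$. The number of irreducible $\mathcal H_c$-representations with central character $W_0'u\exp(\epsilon\nu)$ equals the number of irreducible $\mathbb H_u$-representations with central character $W_u\nu$. This number is finite.*

The cited statement has parameters $\epsilon k_u$ and central character $\epsilon\nu$. Rescaling $\xi$ gives the form above.

### 1.3 Braid groups

Let $\mathfrak v_{\mathbb C}^{\rm reg}$ be the complement of the complexified walls, and let $a,b\in\mathfrak v$ lie in alcoves. The line $a+z(b-a)$ meets the walls only at real $z$. The *positive path* from $a$ to $b$ is obtained by letting $z$ run from $0$ to $1$ through the lower half-plane.

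Fix $p\in C$, say the barycentre of $C\cap\mathbb RR_0$. Send $N_w$ to the pair consisting of $w$ and the positive path from $wp$ to $p$. By [Lek], this identifies the braid group of $W$ with the $W$-equivariant fundamental group of $\mathfrak v_{\mathbb C}^{\rm reg}$. Thus representations of the braid group are the same as $W$-equivariant local systems.

## 2. Hermitian connections

In this chapter we construct the connections and show that their monodromy accounts for all irreducible representations.

### 2.1 Construction

Let $E$ be a finite dimensional representation of $W$ that admits an invariant inner product. Let $k_\alpha$ act by $k_{u,\alpha}$ on the $X$-weight space $E_u$, and put
$$K(\eta)=\tfrac12\sum\nolimits_{\alpha\in R_0^+}\langle\eta,\alpha^\vee\rangle k_\alpha s_\alpha\qquad(\eta\in\mathfrak v).$$
This operator is self-adjoint and commutes with $X$.

Let $\Lambda:\mathfrak v\to\mathrm{End}(E)$ be linear and $W$-equivariant, where $W$ acts on $\mathfrak v$ through $W_0'$. Put
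$$\xi=\tfrac{i}{2\pi}\Lambda+K,\qquad \xi^-=\tfrac{i}{2\pi}\Lambda-K,\qquad\text{so that}\quad \xi^-(\eta)=w_0\,\xi(w_0\eta)\,w_0 .$$

Let $\mathcal D$ be the category of pairs $(E,\Lambda)$ for which the $\xi(\eta)$ commute and have real eigenvalues. We usually denote an object by $E$. Its *weights* are the joint eigenvalues $(u,\nu)$ of $X$ and $\xi$. It is *unitary* if some $W$-invariant inner product makes all $\Lambda(\eta)$ self-adjoint.

**Lemma 2.1.** *The weights of a simple object lie in one $W_0'$-orbit. The simple objects with weights in $W_0'(u,\nu)$ correspond bijectively to the irreducible $\mathbb H_u$-representations with central character $W_u\nu$.*

*Proof.* Since $\Lambda$ commutes with $X$, we may assume that the $X$-weights form one orbit $W_0'u$. Then $(E,\Lambda)$ is equivalent to the data of the $W_u$-representation $E_u$ and a $W_u$-equivariant map $\mathfrak v\to\mathrm{End}(E_u)$.

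On $E_u$ the operators $K(\eta)$ satisfy (1.1), because $s_\alpha$ permutes $R_u^+\setminus\{\alpha\}$ and $\Gamma_u$ permutes $R_u^+$. So equivariance of $\Lambda$ is equivalent to (1.1) for $\xi$.

Every other $X$-weight is $wu$ for some $w$ with $wR_u^+\subset R_0^+$. On $E_{wu}$ we have $\xi(w\eta)=w\xi(\eta)w^{-1}$. Hence the conditions on $\xi$ need only be checked on $E_u$. $\Box$

For $|\zeta|=1$ let $\kappa(\zeta,z)=\lim_m\sum_{|n|\le m}\zeta^n/(z-n)$. Explicitly,
$$\kappa(1,z)=\pi\cot\pi z,\qquad \kappa(e^{2\pi i\sigma},z)=\frac{2\pi i\,e^{2\pi i\sigma z}}{e^{2\pi iz}-1}\quad(0<\sigma<1).\tag{2.1}$$
Writing $z_\alpha=\langle x,\alpha^\vee\rangle$, we define a meromorphic 1-form on $\mathfrak v_{\mathbb C}$ by
$$\begin{aligned}\omega&=\Lambda+\sum_{\alpha>0}\sum_{n\in\mathbb Z}\frac{L(s_{\alpha,n})\,s_{\alpha,n}}{z_\alpha-n}\,dz_\alpha\\
&=\Lambda+\sum_{\alpha>0}\big(L_\alpha^+\kappa(t_\alpha,z_\alpha)+L_\alpha^-\kappa(-t_\alpha,z_\alpha)\big)s_\alpha\,dz_\alpha .\end{aligned}$$
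It is closed, and the first expression shows that it is $W$-equivariant. For strictly dominant $\eta$, the second expression gives
$$\omega_{x+i\tau\eta}\to-2\pi i\,\xi\quad(\tau\to+\infty),\qquad \omega_{x+i\tau\eta}\to-2\pi i\,\xi^-\quad(\tau\to-\infty),\tag{2.2}$$
uniformly for bounded $\mathrm{Im}\,x$.

**Lemma 2.2.** *We have $\omega\wedge\omega=0$ if and only if the $\xi(\eta)$ commute.*

*Proof.* Necessity follows from (2.2). Conversely, suppose that the $\xi(\eta)$ commute.

Near a generic point of the wall $\ell_s=0$, write $\omega=L(s)s\,d\log\ell_s+\omega'$ with $\omega'$ holomorphic and $s$-equivariant. On the wall, the tangential components of $\omega'$ commute with $s$. So $\omega\wedge\omega$ has no pole there, and by Hartogs' theorem it is entire.

Restrict its coefficients to a line $x+z\eta$ with $\eta\in X$ strictly dominant. Their norms are 1-periodic in $z$, and by (2.2) they tend to $0$ as $\mathrm{Im}\,z\to\pm\infty$. Liouville's theorem shows that they vanish. $\Box$

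### 2.2 Monodromy

Assume that $\omega\wedge\omega=0$. Then $df=c\,\omega f$ is integrable for every $c\in\mathbb C$. Let $U_c(a\to b)$ be transport along the positive path, and put
$$\pi_c(N_w)=U_c(wp\to p)\circ w\in GL(E).$$

**Proposition 2.3.**

(a) *$\pi_c$ is a representation of $\mathcal H_c$, and $c\mapsto\pi_c(N_w)$ is entire of exponential type.*

(b) *Its weights are the $u\exp(2\pi ic\nu)$, where $(u,\nu)$ runs over the joint eigenvalues of $X$ and $\xi$.*

(c) *Let $(E,\Lambda)\in\mathcal D$ and fix a $W$-invariant inner product. Then $E^h=(E,\Lambda^*)$ lies in $\mathcal D$. For imaginary $c$, its monodromy is $N_w\mapsto\pi_c(N_{w^{-1}})^*$.*

*Proof.* (a) The braid relations hold by Section 1.3, and the growth estimate is Gronwall's inequality. By continuity it suffices to check the quadratic relation for $c\notin\mathbb R$.

Restrict to the normal line through a generic point of the face of $C$ fixed by $s$. There is a unique fundamental solution $H(z)z^{cL(s)s}$ with $H$ holomorphic and $H(0)=1$. Uniqueness and equivariance give $H(-z)=sH(z)s$. Therefore $\pi_c(N_s)$ is conjugate to $e^{\pi icL(s)s}s$, which satisfies the relation.

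(b) The set where $\mathrm{Im}\,x$ is strictly dominant is convex and $X$-stable, and it misses the walls. For strictly dominant $x\in X$ it contains the interior of the positive path from $p+x$ to $p$.

Hence the $\pi_c(\theta_x)$ are simultaneously conjugate to the operators given by $t_x$ followed by straight transport from $b+x$ to $b$, for any $b$ in this set. Take $b=p+i\tau\eta$ and let $\tau\to\infty$. By (2.2) these operators tend to $e^{2\pi ic\xi(x)}t_x$.

(c) The operator $\xi(\eta)$ for $E^h$ is $-\xi^-(\eta)^*$, so $E^h\in\mathcal D$. Its connection form at $x$ is $\omega_{\bar x}^*$. If $\bar c=-c$, then $\langle f^h(x),f(\bar x)\rangle$ is constant for local solutions $f^h,f$ of the two systems.

Conjugating and reversing the positive path from $a$ to $b$ gives the positive path from $b$ to $a$. Thus $U^h_c(a\to b)=U_c(b\to a)^*$, and the claim follows by equivariance. $\Box$

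### 2.3 The correspondence

The next lemma is a Chern–Weil argument, as in the theory of stable bundles.

**Lemma 2.4.** *Let $E\in\mathcal D$ and $c\notin\mathbb R$. Every $\pi_c$-stable subspace of $E$ is stable under $W$ and $\Lambda$.*

*Proof.* Such a subspace extends to an equivariant flat subbundle on $\mathfrak v_{\mathbb C}^{\rm reg}$. Restrict it to a line $x+z\eta$, with $x\in C$ and $\eta\in X$ strictly dominant. Let $P(z)$ be the orthogonal projection onto its fibre, for a $W$-invariant inner product. Let $\psi$ be a local flat generator of its determinant line. Then
$$h(z):=\partial_z\log\|\psi\|^2=c\;\mathrm{tr}\big(P(z)\,\omega_{x+z\eta}(\eta)\big)$$
is single-valued and 1-periodic. We have $\partial_{\bar z}h\ge0$, with equality everywhere only if the line $\mathbb C\psi$ is constant.

Let $I$ be the integral of $\partial_{\bar z}h$ over the rectangle $0\le\mathrm{Re}\,z\le1$, $|\mathrm{Im}\,z|\le\tau$, with small discs around the poles removed. By Stokes' theorem, $2iI=\oint h\,dz$. The vertical sides cancel. The residues of $\omega$ are self-adjoint, so each shrinking circle contributes an element of $ic\mathbb R+o(1)$.

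The fibre at $z$ is stable under the holonomy over one period. As $\mathrm{Im}\,z\to+\infty$, this holonomy tends to $\Theta=e^{2\pi ic\xi(\eta)}t_\eta$. So every limit point of the fibres is $\Theta$-stable.

Since $c\notin\mathbb R$, the absolute value of an eigenvalue of $\Theta$ determines the corresponding real eigenvalue of $\xi(\eta)$. By the Jordan decomposition, $\xi(\eta)$ is then a polynomial in $\Theta$. Consequently $\mathrm{Im}\,\mathrm{tr}(P\xi(\eta))\to0$, and the upper side contributes an element of $ic\mathbb R+o(1)$. The same holds for the lower side, with $\xi^-$ in place of $\xi$.

Thus $\mathrm{Im}(I/c)\to0$ as the region grows. But $I$ is nonnegative and increases with the region, so $I=0$.

The admissible $\eta$ span $\mathfrak v$. Hence the subbundle is constant on $C$, and therefore everywhere. A constant equivariant flat subbundle is stable under $W$ and $\omega$, so also under $\Lambda$. $\Box$

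**Theorem 2.5.**

(a) *For $c\notin\mathbb R$, the functor $E\mapsto(E,\pi_c)$ is fully faithful and sends simple objects to irreducible representations.*

(b) *For $c\in i\mathbb R^\times$, it gives a bijection from the simple objects of $\mathcal D$ to $\mathrm{Irr}(\mathcal H_c)$.*

(c) *For $c\in i\mathbb R^\times$, a Hermitian form on $E$ is $\mathcal H_c$-invariant if and only if it is $W$-invariant and makes $\Lambda$ self-adjoint.*

*Proof.* For (a), apply Lemma 2.4 to subrepresentations and to graphs of intertwiners.

By (a) and Proposition 2.3(b), the simple objects with weights in $W_0'(u,\nu)$ inject into the irreducible representations with central character $W_0'u\exp(2\pi ic\nu)$. By Lemma 2.1 and Theorem 1.1, these two finite sets have the same size. This proves (b).

By Proposition 2.3(c), an invariant form is an intertwiner from the monodromy of $E$ to that of $E^h$. By (a), this is the same as a morphism $E\to E^h$ in $\mathcal D$, which proves (c). $\Box$

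## 3. Parameter deformations

We now construct one $C^*$-algebra that is the maximal completion of every $\mathcal H_c$ with $c\in i\mathbb R^\times$.

Let $\mathcal X_n$ be the set of objects of $\mathcal D$ on $\mathbb C^n$ that are unitary for the standard inner product. We topologize it by the $W$-action together with $\omega_p$. Using $\omega_p$ rather than $\Lambda$ matters, because $\kappa(\zeta,z)$ jumps at $\zeta=1$.

By (2.1) the jump does not depend on $z$. Hence $\kappa(\zeta,z)-\kappa(\zeta,z')$ is continuous in $\zeta$, and
$$\omega_x(\eta)-\omega_p(\eta)\ \text{ is the image of an element of } C^*(W)\text{ that depends continuously on }x.\tag{3.1}$$

**Lemma 3.1.** *The space $\mathcal X_n$ is compact.*

*Proof.* Since $\xi(\eta)$ has real eigenvalues,
$$0\le\mathrm{Re}\,\mathrm{tr}\,\xi(\eta)^2=\mathrm{tr}\,K(\eta)^2-\tfrac1{4\pi^2}\mathrm{tr}\,\Lambda(\eta)^2 .$$
So $\Lambda$ is bounded on $\mathcal X_n$, and by (2.1) so is $\omega_p$.

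Consider a sequence along which the $W$-actions and the $\omega_p$ converge. By (3.1), the forms $\omega$ converge locally uniformly. The limit is the form attached to the limiting $W$-action and some constant $\Lambda$.

This $\Lambda$ is equivariant and self-adjoint, because those properties of $\omega$ pass to the limit. Flatness passes to the limit too, so the $\xi(\eta)$ commute. Finally, Proposition 2.3(b) shows that $\xi$ has real eigenvalues precisely when all $\pi_1(\theta_x)$ have eigenvalues of absolute value 1. That is a closed condition. $\Box$

Let $\mathfrak A\subset\bigoplus_{n\le|W_0'|}C(\mathcal X_n,M_n(\mathbb C))$ be the $C^*$-algebra generated by $W$ and the $\omega_p(\eta)$. By (3.1) it contains all values of $\omega$. The expansion of $U_c$ in iterated integrals therefore defines homomorphisms
$$\Pi_c:\mathcal H_c\to\mathfrak A,\qquad \Pi_c(h)(E)=\pi_c(h).$$
Each $\Pi_c(N_w)$ is entire in $c$. For imaginary $c$, the map $\Pi_c$ preserves $*$.

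**Theorem 3.2.** *For $c\in i\mathbb R^\times$, the map $\Pi_c$ extends to an isomorphism $C^*_{\max}(\mathcal H_c)\to\mathfrak A$. For $c=0$ it extends to an injection $C^*(W)\to\mathfrak A$. With $L=\log q$, the maps*
$$\zeta_\epsilon=\Pi_{1/2\pi i}^{-1}\circ\Pi_{\epsilon/2\pi i}$$
*have the properties stated in Theorem 2.*

*Proof.* Let $c\ne0$. The centre of $\mathcal H_c$ acts by scalars in any irreducible representation of $C^*_{\max}(\mathcal H_c)$, so such a representation has finite dimension. By Theorem 2.5 it factors through $\Pi_c$. Hence $\Pi_c$ is injective.

Every irreducible representation of $\mathfrak A$ is a summand of a point evaluation. So it is given by a simple unitary object of $\mathcal D$, and $\mathfrak A$ is liminal. By Theorem 2.5(a), these representations remain irreducible and pairwise inequivalent on the image of $\Pi_c$. A $C^*$-subalgebra of a liminal algebra with this property is the whole algebra [Dix, 11.1.6].

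If $u(\alpha)\ne\pm1$ for all roots, then $(\mathrm{Ind}_X^Wu,0)$ is a unitary object. Such $u$ are dense, so these representations are jointly faithful on $C^*(W)$. Hence $\Pi_0$ is injective.

The irreducible representations of the reduced $C^*$-algebra are the tempered ones [DO], [Sol, Section 3.2]. For $\epsilon>0$, Proposition 2.3(b) shows that $\pi_{\epsilon/2\pi i}$ is tempered if and only if all the $\nu$ are nonpositive combinations of simple coroots. This does not depend on $\epsilon$, so $\zeta_\epsilon$ descends. $\Box$

Changing $p$ only conjugates $\Pi_c$ by a unitary element of $\mathfrak A$, namely transport inside $C$.

**Corollary 3.3.** *Let $\mathbf G$ be a split adjoint group, $F$ a nonarchimedean local field, and $e_I$ the idempotent of an Iwahori subgroup. Up to canonical isomorphism, $e_IC^*(\mathbf G(F))e_I$ does not depend on $F$.*

*Proof.* By [BM], an irreducible Iwahori-spherical representation is unitary if and only if its Hecke algebra module is. So this corner is $C^*_{\max}(\mathcal R,q_F)$, and Theorem 3.2 applies. $\Box$

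## 4. Global bases

In this chapter $L$ is positive and rational. Let $A=\mathbb C[v^r:r\in\mathbb Q]$, with complex conjugation acting on the coefficients. Let $\mathcal H_A$ be the Hecke algebra over $A$.

A *polarized $W$-graph* is an $\mathcal H_A$-module with an $A$-basis that satisfies the three conditions of Theorem 3. It has *central character* $uv^{2\nu}$ if every $f\in\mathbb C[X]^{W_0'}$ acts by $f(uv^{2\nu})$.

For $J\subset S$ generating a finite group, let $w_J$ be the longest element of that group.

**Theorem 4.1.** *Let $v_0>1$ and $\nu\in Y\otimes\mathbb Q$. Let $\pi$ be an irreducible representation at $v=v_0$ with central character $uv_0^{2\nu}$. Then $\pi$ is unitary if and only if it is the specialization of a polarized $W$-graph $M$ with central character $uv^{2\nu}$.*

*In that case $M$ can be chosen such that:*

(a) *its specialization at $v^r=e^{\pi icr}$ is irreducible for all $c\notin\mathbb R$, and its form is positive definite for all $v>1$;*

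(b) *for all $J$ and $\lambda$, the sum of the eigenspaces of $N_{w_J}^2$ with eigenvalues $v^{2\lambda'}$, $\lambda'\ge\lambda$, is spanned by $\mathbb C$-linear combinations of the $b_j$.*

*Proof of sufficiency.* Since $M_{v_0}$ is irreducible, so is $M_v$ for all but finitely many $v>1$. By Theorem 2.5, each of these is the monodromy of one of finitely many simple objects. Some object $E$ occurs for uncountably many $v$, and then the characters of $M$ and of the monodromy of $E$ agree identically.

The form on $M_v$ is positive definite for large $v$. By Theorem 2.5(c), $E$ is unitary, and hence so is $\pi$. $\Box$

For the remainder of the proof, let $\pi$ be unitary. Let $E$ be the corresponding simple unitary object, and put $n=\dim E$.

Replacing $(L,\Lambda,c)$ by $(NL,N\Lambda,c/N)$ leaves the monodromy unchanged and replaces $v$ by $v^{1/N}$. We call this *rescaling*. It allows us to assume that $L$ is integral and $\nu\in Y$.

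### 4.1 Periodicity

Write $\mathbb K=\mathbb C(v)$, viewed as a field of meromorphic functions of $c$.

**Lemma 4.2.** *After rescaling, there are a representation $\rho$ of the Hecke algebra on $V=\mathbb K^n$ and a meromorphic matrix function $F$ such that $\pi_c=F(c)\rho F(c)^{-1}$. The traces of the $\rho(N_w)$ are Laurent polynomials, and the $\rho(N_w)$ span $\mathrm{End}_{\mathbb K}(V)$.*

*Proof.* For $c\in i\mathbb R^\times$, the $\pi_{c+2m}$ with $m\in\mathbb Z$ are irreducible representations of one algebra, with one central character. So two of them are equivalent. The same pair of integers works for uncountably many $c$. Therefore the character of $\pi_c$ is periodic, and after rescaling it has period 2.

An entire 2-periodic function of exponential type is a Laurent polynomial in $v$. This applies to $\mathrm{tr}\,\pi_c(N_w)$.

Let $\mathcal B$ be the $\mathbb K$-span of the functions $\pi_c(N_w)$. By Burnside's theorem, $n^2$ of them form a basis of the matrix algebra over the meromorphic functions. The trace form on $\mathcal B$ is $\mathbb K$-valued, so they also form a $\mathbb K$-basis of $\mathcal B$. Thus $\mathcal B$ is central simple of degree $n$. It is split by Tsen's theorem, and the Skolem–Noether theorem provides $F$. $\Box$

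For $T\in\mathrm{End}_{\mathbb K}(V)$ put $T^F=FTF^{-1}$. By Lemma 4.2,
$$d(v)\,T^F(c)\ \text{ is entire of exponential type for some nonzero } d\in\mathbb C[v^{\pm1}].\tag{4.1}$$

The map $B(c)\mapsto B(-\bar c)^*$ is an involution of $\mathcal B$ that fixes $v$ and conjugates $\mathbb C$. Hence it is the adjoint for a Hermitian form $Z$ on $V$. For almost all $v>0$, the form $Z(v)$ is a real multiple of the pullback of the inner product by $F$. So it is definite, and $\|T^F(c)\|$ is the operator norm of $T$ for $\pm Z(v)$.

Diagonalize $Z$ and rescale by 2, so that its diagonal entries have even order at $0$ and at $\infty$. Multiplying the orthogonal basis vectors by powers of $v$, we obtain a basis in which $Z$ has a definite limit as $v\to\infty$. Let $\mathcal L_\infty$ be its span over the local ring at $\infty$. Define $\mathcal L_0$ in the same way.

No further rescaling will be made.

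**Lemma 4.3.** *There is a polynomial matrix $\mathsf S(c)$ with $\det\mathsf S\not\equiv0$ and $\mathsf S(c)\pi_c=\pi_{c+2}\mathsf S(c)$.*

*Proof.* Let $c$ vary in a small disc disjoint from $\mathbb R$. Then $\pi_c\cong\pi_{c+2}$. By Section 1.3 there is a nonzero $W$-equivariant holomorphic function $\Phi:\mathfrak v_{\mathbb C}^{\rm reg}\to\mathrm{End}(E)$ with
$$d\Phi=(c+2)\,\omega\Phi-c\,\Phi\omega.\tag{4.2}$$

Since $\omega$ has simple poles, Gronwall's inequality bounds the pole orders of $\Phi$ along the walls, uniformly in $c$. So $\Psi=\Phi\prod_{\alpha>0}\sin^{2m}(\pi z_\alpha)$ is entire for some fixed $m$.

In an $X$-eigenbasis of $E$, every entry of $\Psi$ has a Fourier expansion $\sum a_y e^{2\pi i\langle x,y\rangle}$, with $y$ in a fixed coset of $Y$ in $Y\otimes\mathbb R$.

For regular $\eta$, the form $\omega$ is bounded on $\mathfrak v+i[1,\infty)\eta$. Hence $\Psi(x+i\tau\eta)=O(e^{a\tau})$, with $a$ independent of $c$. It follows that $a_y=0$ unless $-2\pi\langle\eta,y\rangle\le a$. Apply this to a basis of regular vectors and to their negatives. Only finitely many $y$ remain.

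So $\Phi$ lies in a finite dimensional space of equivariant functions that does not depend on $c$. On this space, (4.2) is a linear system with coefficients polynomial in $c$. It has nonzero solutions throughout the disc, so it has a nonzero polynomial solution $\Phi_c$.

Put $\mathsf S(c)=\Phi_c(p)$. This is not identically zero, because a solution of (4.2) is determined by its value at $p$. By Schur's lemma it is generically invertible. $\Box$

**Lemma 4.4.** *There is a $\rho$-stable $\mathbb C[v^{\pm1}]$-lattice $\Delta\subset V$ with the following property. In a basis of $\Delta$, the germ of $F$ at $c_0$ is a scalar function times an invertible holomorphic matrix. This holds for all $c_0\notin\mathbb R$, and for all but finitely many $c_0\ge0$.*

*Proof.* Choose $w_1,\dots,w_{n^2}$ such that $D(v)=\det\big(\mathrm{tr}\,\rho(N_{w_i}N_{w_j})\big)\ne0$. All $\rho(N_w)$ lie in the trace dual of the $\mathbb C[v^{\pm1}]$-span of the $\rho(N_{w_i})$. Hence a stable lattice $\Delta'$ exists.

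For every $c_0$, let $\Delta(c_0)$ be the image under $F^{-1}$ of the holomorphic germs at $c_0$. It is a stable local lattice at $v=e^{\pi ic_0}$.

Suppose that $D$ is nonzero at this point, or that $c_0\notin\mathbb R$. Then the $\rho(N_w)$ span the endomorphism ring of $\Delta(c_0)$; in the second case this follows from Burnside's theorem and Nakayama's lemma. So all stable local lattices at this point are homothetic.

The matrix $F(c+2)^{-1}\mathsf S(c)F(c)$ commutes with $\rho$, so it is scalar. Hence $\Delta(c_0)$ and $\Delta(c_0+2)$ are homothetic whenever $\det\mathsf S(c_0)\ne0$. Thus the homothety class of $\Delta(c_0+2m)$ is constant for large $m$.

Define $\Delta$ by modifying $\Delta'$ at the finitely many zeros of $D$, so that it lies in this class at each of them. $\Box$

### 4.2 A vanishing theorem

Note that $v\to\infty$ corresponds to $c\to-i\infty$, and $v\to0$ to $c\to+i\infty$.

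**Lemma 4.5.** *Let $f$ be meromorphic near $\{\mathrm{Re}\,c\ge0\}$, with finitely many poles in this half-plane. Suppose that $d(v)f(c)=O(e^{a|c|})$ there, for some nonzero Laurent polynomial $d$. If $f$ is bounded as $c\to+i\infty$ and decays exponentially as $c\to-i\infty$, then $f=0$.*

*Proof.* Remove the poles $c_j$ by multiplying with factors $(c-c_j)/(c+1)$.

Outside small disjoint discs around its zeros, $|d(e^{\pi ic})|$ has an exponential lower bound. Only finitely many of these discs meet the imaginary axis. By the maximum principle, $f$ has exponential type in the half-plane.

The function $f(c)\overline{f(\bar c)}$ then has exponential type in the half-plane and decays exponentially in both imaginary directions. By Carlson's theorem [Tit, §5.8], such a function is zero. $\Box$

**Proposition 4.6.** *There are an integer $e$ and a common basis of $\Delta$, $\mathcal L_0$ and $v^e\mathcal L_\infty$.*

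*Proof.* By the Birkhoff–Grothendieck theorem, there are a common basis $b_j$ of $\Delta$ and $\mathcal L_0$ and integers $e_j$ such that the $v^{-e_j}b_j$ form a basis of $\mathcal L_\infty$.

Suppose that $e_i<e_j$. Let $T$ send $b_j$ to $b_i$ and kill the other basis vectors. Then:

- $T$ preserves $\Delta$, so $T^F$ has finitely many poles with $\mathrm{Re}\,c\ge0$, by Lemma 4.4;
- $T$ preserves $\mathcal L_0$, so $T^F$ is bounded as $c\to+i\infty$;
- $T\mathcal L_\infty\subset v^{-1}\mathcal L_\infty$, so $T^F$ decays exponentially as $c\to-i\infty$.

By (4.1) and Lemma 4.5 we get $T^F=0$, a contradiction. $\Box$

Let $V_{\mathbb C}=\Delta\cap\mathcal L_0\cap v^e\mathcal L_\infty$. This is the $\mathbb C$-span of the common basis, and we call its elements *constant*. Up to scalar functions, $Z$ has definite limits on $V_{\mathbb C}$ at both $v=0$ and $v=\infty$.

The algebra $\mathrm{End}(V_{\mathbb C})$ is intrinsic. It corresponds to the elements of $\mathcal B$ that have finitely many poles in the right half-plane and stay bounded as $c\to\pm i\infty$. For $\pi$ it plays the role of the asymptotic Hecke algebra.

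### 4.3 Parahoric subalgebras

**Proposition 4.7.** *The operator $\rho(N_{w_J}^2)$ is diagonalizable, with eigenvalues of the form $v^{2\lambda'}$. For every $\lambda$, the sum $U$ of its eigenspaces with $\lambda'\ge\lambda$ is spanned by constant vectors.*

*Proof.* Choose $x_J$ in the open face of $C$ of type $J$. On the line $x_J+z(p-x_J)$ our equation reads
$$f'=c\,\big(\Omega/z+B(z)\big)f,\qquad \Omega=\sum\nolimits_{t}L(t)\,t .$$
Here $t$ runs over the reflections in $\langle J\rangle$. The function $B$ is holomorphic near $[0,1]$ and self-adjoint on $[0,1]$.

A small positive loop around $z=0$ consists of two positive paths, from $C$ to $w_JC$ and back. So its holonomy represents $N_{w_J}^2$. For $c\notin\mathbb R$ there are no resonances, and this holonomy is conjugate to $e^{2\pi ic\Omega}$. That proves the first assertion.

Let $r=\dim U$ and pass to $\bigwedge^rE$, where $\Omega$ and $B$ act as derivations. The largest eigenvalue $\mu$ of $\Omega$ on this space is simple. Let $g_0$ be a unit eigenvector for it.

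For $j\ge1$, the operators $j+c(\mu-\Omega)$ are invertible on a neighbourhood of $\{\mathrm{Re}\,c\ge0\}$. So the Frobenius recursion gives a solution $z^{c\mu}g(c,z)$, holomorphic in $c$ there, with $g(c,0)=g_0$. For $0<z\le1$ and $\mathrm{Re}\,c\geq 0$,
$$\frac{d}{dz}\|g\|^2=2\,\mathrm{Re}(c)\,\Big\langle\Big(\frac{\Omega-\mu}{z}+B\Big)g,g\Big\rangle\le2a\,\mathrm{Re}(c)\,\|g\|^2,$$
where $a=\max_{[0,1]}\|B\|$. Thus $\psi(c)=g(c,1)$ is nonzero and satisfies $\|\psi(c)\|\le e^{a\,\mathrm{Re}\,c}$. It is an eigenvector of $N_{w_J}^2$ with eigenvalue $v^{2\mu}$. So for generic $c$ it spans $F(c)\bigwedge^rU$.

Let $m=m_0+m_1v+\dots+m_kv^k$ generate $\bigwedge^rU\cap\bigwedge^r\Delta$, with constant $m_j$ and $m_0,m_k\ne0$. We must show that $k=0$.

As $m$ is primitive, there is a $T\in\mathrm{End}(\bigwedge^r\Delta)$ with $Tm=m_0$. This $T$ is the compression to $\bigwedge^r$ of a sum of tensor products of endomorphisms of $\Delta$. Hence $T^F$ satisfies (4.1) and has finitely many poles with $\mathrm{Re}\,c\ge0$.

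The function $T^F\psi$ is not identically zero. On the imaginary axis,
$$\|T^F\psi\|^2\le Z(m_0,m_0)/Z(m,m).$$
The right side is bounded as $v\to0$ and is $O(v^{-2k})$ as $v\to\infty$. Lemma 4.5 forces $k=0$. $\Box$

*Completion of the proof of Theorem 4.1.* Put $M=A\otimes\Delta$. By Lemma 4.4, its specialization at any $c\notin\mathbb R$ is $\pi_c$. In particular it specializes to $\pi$, and it has the required central character.

Multiply $Z$ by an element of $\mathbb R(v)$ so that its entries on $V_{\mathbb C}$ are coprime Laurent polynomials and it has a positive definite limit $Q$ at $v=\infty$. For $v>1$, the form $Z(v)$ is nonzero and invariant on an irreducible module. So it is nondegenerate, and by continuity it is positive definite. This gives (a), while (b) is Proposition 4.7.

Elements of length zero preserve $\Delta$ and are unitary for $Z$. They therefore preserve all three lattices and act by constant matrices.

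For $s\in S$ consider
$$P_s=\frac{\rho(N_s)+v^{-L(s)}}{v^{L(s)}+v^{-L(s)}} .$$
This is a $Z$-orthogonal projection, so its matrix in a constant basis is regular at $0$ and $\infty$. By Proposition 4.7 with $J=\{s\}$, its image is $\mathbb K\otimes U_s$ for a subspace $U_s\subset V_{\mathbb C}$. Its value $p_s$ at $\infty$ is the $Q$-orthogonal projection onto $U_s$, and
$$p_s=\lim_{v\to\infty}v^{-L(s)}\rho(N_s).$$

We claim that the $p_s$ commute. Let $s\ne t$. If $st$ has finite order, a power of $N_sN_t$ equals $N_{w_J}^2$ for $J=\{s,t\}$. Otherwise $N_sN_t$ is conjugate to $\theta_\alpha$ for a root $\alpha$.

In both cases the absolute values of the eigenvalues of $N_sN_t$ are powers of $v$, for $v>1$. Hence the eigenvalues of $p_sp_t$ have absolute value 0 or 1. For two orthogonal projections, this means that they commute.

Choose a $Q$-orthonormal basis $b_j$ of $V_{\mathbb C}$ that diagonalizes all $p_s$, and put $I_j=\{s:b_j\in U_s\}$. Then $Z(b_i,b_j)-\delta_{ij}$ involves only negative powers of $v$.

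If $s\in I_j$, then $N_sb_j=v^{L(s)}b_j$. If $s\notin I_j$, then $P_sb_j$ is regular at $0$ and vanishes at $\infty$. So the vector
$$(N_s+v^{-L(s)})b_j=(v^{L(s)}+v^{-L(s)})P_sb_j\ \in\ \mathbb C[v^{\pm1}]\otimes U_s$$
involves only exponents in $[-L(s),L(s))$. Undoing the rescaling preserves all these conditions. $\Box$

**Corollary 4.8.** *Let $\tau$ be an irreducible unitary Iwahori-spherical representation of a split reductive $p$-adic group, with rational exponent $\nu$. Then $\tau^I$ has a basis such that, for every parahoric subgroup $P\supset I$, the space $\tau^P$ is spanned by a subset of this basis.*

*Proof.* If $P$ has type $J$, then $\tau^P=\bigcap_{s\in J}U_s$. This is spanned by the $b_j$ with $J\subset I_j$. $\Box$

Unitarity cannot be dropped here. The principal series of $GL_3$ that contains the trivial representation has a constituent with $\dim\tau^I=2$. There the three spaces $\tau^P$ with $|J|=1$ are distinct lines.

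### 4.4 Example: type $A_1^{(1)}$

Let $W=\langle s_0,s_1\rangle$, with weights $L_0\le L_1$. Put $\delta=L_1-L_0$ and $[a]=v^a+v^{-a}$. Consider the principal series on which $N_{s_0}N_{s_1}$ has eigenvalues $v^{\pm r}$, where $r\ge0$ is rational.

Take two vertices with $I_j=\{s_j\}$, and let $\mu_j$ be the coefficient of $b_j$ in $N_{s_j}b_{1-j}$. Computing the trace of $N_{s_0}N_{s_1}$ gives $\mu_0\mu_1=[r]+[\delta]$. An invariant form is
$$(b_0,b_0)=\mu_1[L_0],\qquad (b_1,b_1)=\mu_0[L_1],\qquad (b_0,b_1)=\mu_0\mu_1 .$$
The two diagonal entries have the same leading term if we take
$$(\mu_0,\mu_1)=\big(1,\,[r]+[\delta]\big)\ \text{ for } r<\delta,\qquad (\mu_0,\mu_1)=\Big(\big[\tfrac{r-\delta}2\big],\big[\tfrac{r+\delta}2\big]\Big)\ \text{ for } r>\delta .$$
For $r=\delta$, take $(\mu_0,\mu_1)=(\sqrt2,\sqrt2\,[\delta])$ if $\delta>0$, and $(2,2)$ if $\delta=0$.

After dividing the form by that leading term, the degree bounds and almost orthonormality hold exactly when $r<L_0+L_1$. This is the range of the complementary series.
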